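\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\el}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Totally real Galois groups]{Isomorphisms of totally real Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Neukirch--Uchida theorems for totally real extensions whose degree involves only one or two primes. Every totally real number field is determined by its maximal pro-$\{3,7\}$ Galois group. A single odd prime $p$ suffices if some completion of the field above $p$ contains the $p$-th roots of unity. The proofs are unconditional.
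\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Neukirch and Uchida (\cite{Neukirch}, \cite{Uchida}), every isomorphism between the absolute Galois groups of two number fields comes from an isomorphism of fields. One would like to know how much of the Galois group is needed. Uchida showed that the maximal prosolvable quotient is enough, and Karshon and Shusterman \cite{KS} that the maximal pro-$\ell$-by-cyclotomic quotient is enough. The maximal two-step nilpotent quotient is not, by work of Koymans and Pagano \cite{KP}.

For a set $\Sigma$ of prime numbers, let $K^\Sigma$ be the maximal pro-$\Sigma$ extension of a number field $K$. Shimizu \cite{Shimizu1} proved the theorem for $\Gal(K^\Sigma/K)$ when $\Sigma$ has positive upper Dirichlet density, and asked whether one prime suffices. We consider his question for finite sets of primes.

\begin{question}\label{question}
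Let $\Sigma$ be finite and non-empty. Is every isomorphism $\Gal(K_1^\Sigma/K_1)\rightarrow \Gal(K_2^\Sigma/K_2)$ induced by an isomorphism of fields?
\end{question}

Shimizu \cite{Shimizu2} has recently shown that the answer is yes if one of the fields $K_i^\Sigma$ has a complex place. He assumes the algebraic independence of $p$-adic logarithms of algebraic numbers, of which a proof has been announced by OpenAI. He also announces an unconditional proof when $\Sigma=\{p\}$ and $\mu_p\subset K_1$. His argument compares Frobenius elements in the compositum of all $\Z_p$-extensions, and needs at least two independent ones. According to Leopoldt's conjecture, a totally real field has only one. This leaves the case where the fields are totally real and $\Sigma$ consists of odd primes. As far as we know, the question had not been answered there for any field or any finite $\Sigma$.

In this paper we take $K_1$ totally real, $K_2$ arbitrary, and $\Sigma$ a set of odd primes. We prove, with no unproved hypothesis, that the answer is yes in each of the following cases (Corollary \ref{odd}):
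\begin{itemize}
\item $\Sigma$ contains two primes $\ell$ and $p$ with $p\equiv 1 \bmod \ell$. Thus $\Sigma=\{3,7\}$ works for {\it every} totally real field.
\item $\Sigma$ contains a prime $p$ such that some completion of $K_1$ above $p$ contains $\mu_p$. Here one may take $\Sigma=\{p\}$.
\end{itemize}
We obtain the same conclusion for the maximal totally real $2$-extensions of arbitrary totally real fields (Corollary \ref{two}). All of these are cases of Theorem \ref{main}. We do not answer Question \ref{question} in full: for instance, $K_1=\Q$ with $\Sigma=\{3\}$ remains open. In all remaining totally real cases we show that an isomorphism is induced by a field isomorphism as soon as it respects one decomposition group above one prime of $\Sigma$ (Theorem \ref{criterion}).

In place of Frobenius elements we use Kummer classes. The pro-$p$ part of the cyclotomic character is the twist of $\Q_p(1)$ by an odd character, and over a totally real field units do not contribute to odd eigenspaces. A class ramified at one auxiliary prime is therefore determined by its valuation there (\S\ref{kummer}). We keep this prime fixed and twist by a varying character of order $p$. Localising at $p$ gives infinitely many linear relations between $p$-adic logarithms, all with the same coefficients. A theorem of Waldschmidt then shows that the given isomorphism acts on many characters as an element of $\Gal(\Qbar/\Q)$ does (\S\ref{logs}). The use of $p$-adic logarithms and of Waldschmidt's theorem in such problems is due to Takahashi and Shimizu; see the introduction of \cite{Shimizu2}.

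\subsection{\it Notation}

All algebraic extensions of $\Q$ lie in a fixed algebraic closure $\Qbar$. We write $G_k$ for the absolute Galois group of a field $k$. Homomorphisms of profinite groups and cohomology groups are continuous. A prime of a field is a finite place. If $v$ is a prime of $\Omega\subset\Qbar$, we write $\Omega_v$ for the union of the completions at $v$ of the number fields in $\Omega$. We let $P_\ell(\Omega)$ be the set of primes $v$ with $\mu_\ell\subset\Omega_v$.

Throughout, $\Omega/K$ and $\Omega_i/K_i$ ($i=1,2$) are Galois extensions of number fields $K$ and $K_i$, and $D_v$ is the decomposition group at $v$. We are given an isomorphism
$$\sigma:\Gal(\Omega_1/K_1)\longrightarrow\Gal(\Omega_2/K_2).$$
We say that it is {\it induced} by a field isomorphism $\tau:\Omega_1\rightarrow\Omega_2$ if $\tau(K_1)=K_2$ and $\sigma(g)=\tau g\tau^{-1}$ for all $g$. The letters $L$, $L_i$ denote finite Galois subextensions of $\Omega/K$, $\Omega_i/K_i$, and $L_2$ always corresponds to $L_1$ under $\sigma$.

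For a prime number $p$, we fix an embedding $\Qbar\subset\Cp$ and call $\p$ the prime it defines. We normalise the $p$-adic logarithm by $\log p=0$. We factor the $p$-adic cyclotomic character as $\chi=\omega\kappa$, where $\omega$ has finite order and $\kappa$ takes values in $1+2p\Z_p$. Then $\omega$ is odd and cuts out $\Q(\mu_{2p})$, while $\kappa$ cuts out the cyclotomic $\Z_p$-extension of $\Q$. We allow $p=2$.

\section{Some local theory}\label{local}

The arguments of this section go back to Neukirch. For maximal pro-$\ell$ extensions they are in \cite[\S1]{Shimizu2}. We give proofs because we need other extensions, including ones in which the real places are required to split.

\subsection{Saturated fields}

Let $\ell$ be any prime number.

\begin{definition}
The field $\Omega$ is $\ell$-saturated if it has no cyclic extension of degree $\ell$ in which all real places split.
\end{definition}

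The condition at the real places is empty if $\ell$ is odd. The field $K^\Sigma$ is $\ell$-saturated for every $\ell\in\Sigma$. An $\ell$-saturated field has no $\Z_\ell$-extension.

\begin{lemma}\label{saturated}
Suppose that $\Omega$ is $\ell$-saturated.

(a) For every finite set $S$ of primes of $L$, the restriction map
$$\Hom(\Gal(\Omega/L),\Z/\ell)\longrightarrow\prod_{v\in S}\Hom(G_{L_v},\Z/\ell)$$
is surjective.

(b) The field $\Omega_v$ has no cyclic extension of degree $\ell$. If $H\subset D_v$ is a closed subgroup with fixed field $k\subset\Omega_v$, and $A$ is a finite $H$-module of $\ell$-power order, then $H^i(H,A)=H^i(k,A)$ for all $i$.

(c) If an open subgroup of $D_v$ is contained in $D_{v'}$, then $v=v'$.
\end{lemma}

\begin{proof}
The Grunwald--Wang theorem has no special case in prime degree \cite[Chapter IX]{NSW}. It gives a character of $G_L$ with the prescribed restrictions at $S$ which is trivial at the real places. By saturation this character is trivial on $G_\Omega$. This proves (a).

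A cyclic extension of degree $\ell$ of $\Omega_v$ would come from one of some $L_v$, and these lie in $\Omega_v$ by (a). In particular $\ell^\infty$ divides the degree of $\Omega_v$, so its $\ell$-cohomological dimension is at most $1$. Hence $H^i(\Omega_v,A)=0$ for $i>0$, and (b) follows from the Hochschild--Serre spectral sequence.

For (c), suppose that $v\neq v'$ and let $U$ be open in $D_v$. Take $L$ so large that $v$ and $v'$ differ on $L$ and $D_v\cap\Gal(\Omega/L)\subset U$. By (a), some character of $\Gal(\Omega/L)$ is non-trivial at $v$ and trivial at $v'$. So $U\not\subset D_{v'}$.
\end{proof}

\subsection{Decomposition groups}

\begin{prop}\label{correspondence}
Suppose that $\Omega_1$ and $\Omega_2$ are $\ell$-saturated. There is a bijection $\phi:P_\ell(\Omega_1)\rightarrow P_\ell(\Omega_2)$ such that $\phi(gv)=\sigma(g)\phi(v)$ and $\sigma(D_v)=D_{\phi(v)}$ for all $g$ and $v$.
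\end{prop}

\begin{proof}
Suppose first that the Galois groups are pro-$\ell$. Let $v\in P_\ell(\Omega_1)$, so that $\mu_\ell\subset K_{1,v}$. Put $H=\sigma(D_v)$, and let $M\subset\Omega_2$ be its fixed field. By Lemma \ref{saturated}(b), $H$ has finite cohomological dimension, so it is torsion-free. Hence the complex conjugations in $G_M$ have trivial image in $H$. By the same lemma and local class field theory, $H^2(H,\F_\ell)$ has order $\ell$, and its restriction to every proper closed subgroup of $H$ is zero. Let $a$ be a generator.

\begin{lemma}
The image of $a$ in $H^2(M,\F_\ell)$ is not zero.
\end{lemma}

\begin{proof}
Let $\widetilde H$ be the central extension of $H$ by $\F_\ell$ defined by $a$. If the image is zero, the map $G_M\rightarrow H$ lifts to a homomorphism $\rho:G_M\rightarrow\widetilde H$. It sends the complex conjugations into $\F_\ell$, and so kills them if $\ell$ is odd. If $\ell=2$, their images define a continuous function on the profinite set of real places of $M$. By weak approximation in a number field contained in $M$, this function is the sign of some $b\in M^*$. After multiplying $\rho$ by the character of $M(\sqrt b)/M$, we may again assume that it kills the complex conjugations. By saturation, $\rho$ is then trivial on $G_{\Omega_2}$. So $\widetilde H\rightarrow H$ splits, a contradiction.
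\end{proof}

The Hasse principle holds for $H^2(M,\F_\ell)$. Indeed this group injects into the Brauer group of $M(\mu_\ell)$, and the Hasse principle for Brauer groups extends to infinite algebraic extensions of $\Q$ by compactness. So $a$ has non-zero image in $H^2(M_w,\F_\ell)$ for some place $w$ of $\Omega_2$, which is necessarily finite. By local duality $w\in P_\ell(\Omega_2)$. The restriction of $a$ to $H\cap D_w$ is not zero, so $H\subset D_w$.

In the same way $\sigma^{-1}(D_w)\subset D_{v'}$ for some $v'$, and $v'=v$ by Lemma \ref{saturated}(c). Thus $\sigma(D_v)=D_w$. This determines $w=\phi(v)$, and the proposition follows in the pro-$\ell$ case.

In general, let $\Omega_i(L_i)$ be the maximal pro-$\ell$ extension of $L_i$ inside $\Omega_i$. It is $\ell$-saturated and Galois over $K_i$. These fields increase with $L_i$, and their union is $\Omega_i$. Let $v\in P_\ell(\Omega_1)$. For $L_1$ large we have $\mu_\ell\subset L_{1,v}$, and the pro-$\ell$ case attaches to $v$ a prime $w(L_2)$ of $\Omega_2(L_2)$. If $L_2\subset L_2'$, the image of the decomposition group of $w(L_2')$ is open in that of $w(L_2)$, since the same is true for $v$. By Lemma \ref{saturated}(c), $w(L_2')$ lies above $w(L_2)$. So these primes define a prime $\phi(v)\in P_\ell(\Omega_2)$. The construction commutes with conjugation, and applied to $\sigma^{-1}$ it gives the inverse map. An equivariant bijection preserves stabilisers, so $\sigma(D_v)=D_{\phi(v)}$.
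\end{proof}

If $\Omega$ is $p$-saturated, then $\kappa$ factors through $\Gal(\Omega/K)$. For $v\in P_p(\Omega)$ we have $\mu_{p^\infty}\subset\Omega_v$ by Lemma \ref{saturated}(b), so $\chi$ and $\omega$ are characters of $D_v$.

\begin{lemma}\label{cyclotomic}
Suppose that $\Omega_1$ and $\Omega_2$ are $p$-saturated.

(a) If $\sigma(D_v)=D_w$, then $v$ lies above $p$ if and only if $w$ does.

(b) For $v\in P_p(\Omega_1)$, we have $\chi\circ\sigma=\chi$ and $\omega\circ\sigma=\omega$ on $D_v$.

(c) We have $\kappa\circ\sigma=\kappa$ on $\Gal(\Omega_1/K_1)$.
\end{lemma}

\begin{proof}
We use Lemma \ref{saturated}(b) to compute cohomology. The dimension of $H^1(U,\F_p)$, for $U$ open in $D_v$, is unbounded if $v\mid p$ and at most $2$ otherwise. This gives (a).

By local duality, $\chi$ is the only character $\theta:D_v\rightarrow\Z_p^*$ for which $H^2(D_v,(\Z/p^n)(\theta))$ has order $p^n$ for all $n$. The same holds at $\phi(v)$. This gives (b).

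The character $(\kappa\circ\sigma)\kappa^{-1}$ cuts out a pro-$p$ extension of $K_1$. By (b), every prime that splits completely in $K_1(\mu_p)$ splits completely in this extension. By Chebotarev's theorem it is contained in $K_1(\mu_p)$, whose degree over $K_1$ is prime to $p$. So it is trivial.
\end{proof}

\section{Kummer classes at an auxiliary prime}\label{kummer}

Let $E=\Q_p(\mu_p)\subset\Cp$, and let $E_0$ be the number field generated by the roots of unity of $E$. These fields serve as coefficients: in tensor products such as $E_0\otimes_\Z\Qbar^*\subset\Cp\otimes_\Z\Qbar^*$, Galois groups act on the second factor only. We fix a generator of $\Z_p(1)$. For a number field or local field $k$ of characteristic zero, Kummer theory then gives
$$H^1(k,E(\chi))=E\otimes_{\Z_p}\widehat{k^*},\qquad \widehat{k^*}=\varprojlim_n k^*/(k^*)^{p^n}.$$

\subsection{Odd twists}

Let $\Omega$ be $p$-saturated, and put
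$$X_L=\Hom(\Gal(\Omega/L),\mu_p(E)).$$
This group is infinite by Lemma \ref{saturated}(a). For $\psi\in X_L$ we set
$$H(\psi)=H^1(\Gal(\Omega/L),E(\psi\kappa)).$$
As $\Omega$ has no $\Z_p$-extension, $H(\psi)=H^1(L,E(\psi\kappa))$. In the same way, the $H^1$ of a decomposition group in $\Gal(\Omega/L)$ is that of the corresponding completion of $L$.

Let $\eta=\omega\psi^{-1}$, and let $M/L$ be the cyclic extension that it cuts out. Since $\psi\kappa=\chi\eta^{-1}$, restriction identifies $H(\psi)$ with the $\eta$-eigenspace of $\Gal(M/L)$ in $E\otimes\widehat{M^*}$.

At a prime $\q\nmid p$, the valuation is an isomorphism $E\otimes\widehat{M_\q^*}\simeq E$. So $H^1(L_\q,E(\psi\kappa))$ vanishes unless $\eta$ is trivial at $\q$. In that case $\mu_p\subset L_\q$, and the normalised valuation $\ord_\q$ identifies this group with $E$.

We let $U(\psi)\subset H(\psi)$ be the space of classes which are trivial at every prime not above $p$.

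\begin{lemma}\label{nounits}
Suppose that $\Omega$ is totally real and that $\eta$ is non-trivial at every prime of $L$ above $p$. Then $U(\psi)=0$.
\end{lemma}

\begin{proof}
An element of $\widehat{M^*}$ whose valuations vanish outside a finite set $S$ of primes lies in the $p$-adic completion of the group of $S$-units \cite[Proposition 2.4(a)]{KW}. So $U(\psi)$ is the $\eta$-eigenspace of $E\otimes\mathcal O_M[1/p]^*$. The valuations above $p$ vanish on it, since $\eta$ is non-trivial on each of their decomposition groups. Hence it lies in $E\otimes\mathcal O_M^*$.

The character $\psi$ is totally even, so $\eta$ is totally odd and $M$ is a CM field. Complex conjugation acts by $-1$ on the $\eta$-eigenspace, and trivially on $E\otimes\mathcal O_M^*$.
\end{proof}

Let $\q\nmid p$ be a prime of $\Qbar$ at which $\eta$ is trivial. Choose $h\geq1$ and $\pi\in M^*$ with $(\pi)=(\q|_M)^h$, and put
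\begin{equation}\label{element}
x(\psi,\q)=\frac1h\sum_{g\in\Gal(M/L)}\eta(g)^{-1}\otimes g\pi\ \in\ E_0\otimes M^*.
\end{equation}
The group $G_L$ acts on this element by $\eta$, so it defines a class in $H(\psi)$. It has valuation $0$ at the primes not above $\q|_L$. It has valuation $1$ at $\q$, because $\q|_L$ splits completely in $M$.

\subsection{Transport by $\sigma$}\label{transport}

We now suppose that $\Omega_1$ and $\Omega_2$ are $p$-saturated and that $\Omega_1$ is totally real. Let $\phi$ be the bijection of Proposition \ref{correspondence} for $\ell=p$, and fix $L_1$. For $\psi\in X_{L_1}$ put $\sigma\psi=\psi\circ\sigma^{-1}\in X_{L_2}$. By Lemma \ref{cyclotomic}(c), $\sigma$ induces an isomorphism
$$\sigma_*:H(\psi)\longrightarrow H(\sigma\psi).$$
Away from $p$, a class can have non-zero localisation only at primes in $P_p(\Omega_i)$, and these are matched by $\phi$. With Lemma \ref{cyclotomic}(a), this gives $\sigma_*U(\psi)=U(\sigma\psi)$.

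Fix a prime $\q_1\nmid p$ of $\Qbar$ such that $\mu_{2p}\subset L_{1,\q_1}$, and a prime $\q_2$ of $\Qbar$ above $\phi(\q_1|_{\Omega_1})$. By Lemma \ref{cyclotomic} we have $\q_2\nmid p$ and $\mu_{2p}\subset L_{2,\q_2}$.

By Lemma \ref{saturated}(a) there is a character $\psi_0\in X_{L_1}$ which is trivial at $\q_1$ and differs from $\omega$ at each prime of $L_1$ above $p$. Let $\Psi$ be the set of $\psi\in X_{L_1}$ that agree with $\psi_0$ at $\q_1$ and at all primes above $p$. It is a coset of a subgroup of finite index. For $\psi\in\Psi$, formula (\ref{element}) defines elements
$$x_\psi=x(\psi,\q_1),\qquad y_\psi=x(\sigma\psi,\q_2)$$
of $E_0\otimes\Qbar^*$.

\begin{prop}\label{scalar}
There is a constant $u\in E^*$ such that $\sigma_*x_\psi=u\,y_\psi$ in $H(\sigma\psi)$ for all $\psi\in\Psi$.
\end{prop}

\begin{proof}
On the decomposition groups at $\q_1$ and $\q_2$, the coefficient modules are $E(\kappa)=E(\chi)$, whatever $\psi\in\Psi$ may be. The local isomorphism
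$$E=H^1(L_{1,\q_1},E(\chi))\longrightarrow H^1(L_{2,\q_2},E(\chi))=E$$
induced by $\sigma$ is therefore multiplication by a constant $u$ that does not depend on $\psi$. The class $\sigma_*x_\psi-uy_\psi$ is trivial at $\q_2$. Both of its terms are trivial at the other primes of $L_2$ not above $p$. So it belongs to $U(\sigma\psi)=\sigma_*U(\psi)$, which is zero by Lemma \ref{nounits}.
\end{proof}

\section{Relations between $p$-adic logarithms}\label{logs}

\subsection{Waldschmidt's theorem}

Let $\el=\log\Qbar^*$, a $\Q$-subspace of $\Cp$. The following theorem is the only result on transcendence that we use. See \cite[Th\'eor\`eme 2.1.p]{Waldschmidt}, and \cite{Dasgupta} for this formulation.

\begin{theorem}\label{WM} (Waldschmidt, Masser)
Let $B$ be an $m\times n$ matrix with entries in $\el$ and of rank less than $mn/(m+n)$. There are $P\in\mathrm{GL}_m(\Q)$ and $Q\in\mathrm{GL}_n(\Q)$ such that $PBQ$ has a zero block of size $m'\times n'$, with $m'/m+n'/n>1$.
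\end{theorem}

We extend the logarithm to a $\Cp$-linear map $\log:\Cp\otimes\Qbar^*\rightarrow\Cp$. The next consequence is due to Emsalem \cite{Emsalem}.

\begin{cor}\label{finite}
Let $\Xi\subset\Cp$ be a $\Q$-subspace of finite dimension. The kernel of $\log$ on $\Xi\otimes\Qbar^*$ has finite dimension over $\Q$. In particular it is fixed by an open subgroup of $G_\Q$.
\end{cor}

\begin{proof}
The kernel of $\Q\otimes\Qbar^*\rightarrow\el$ is the line spanned by $p$. So it is enough to show, by induction on $m=\dim\Xi$, that the kernel of the product map $\Xi\otimes_\Q\el\rightarrow\Cp$ has dimension at most $m(m-1)$.

Suppose that it contains $n>m(m-1)$ independent elements. Their coordinates in a basis of $\Xi$ are the columns of an $m\times n$ matrix of rank at most $m-1<mn/(m+n)$. Theorem \ref{WM} gives a subspace $\Xi'\subset\Xi$ of dimension $d=m-m'<m$ such that $\Xi'\otimes\el$ contains $n'$ independent elements of the kernel. Here $n'>nd/m\geq d(m-1)\geq d(d-1)$, contrary to the induction hypothesis.
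\end{proof}

\subsection{Characters of order $p$}

If $N$ is a Galois number field, an element $\delta\in G_\Q$ acts on the characters of $G_N$ by $(\delta\psi)(g)=\psi(\delta^{-1}g\delta)$.

\begin{prop}\label{characters}
In the situation of \S\ref{transport}, suppose that $\sigma$ maps the decomposition group of $\p|_{\Omega_1}$ onto that of $\p|_{\Omega_2}$. Then there are a Galois number field $N\supset L_1L_2$, an element $\delta\in G_\Q$ and a subgroup $Y\subset X_{L_1}$ of finite index such that $\sigma\psi=\delta\psi$ on $G_N$ for all $\psi\in Y$.
\end{prop}

\begin{proof}
All $\psi\in\Psi$ have the same restriction at $\p$. So the spaces
$$W_1=H^1(L_{1,\p},E(\psi\kappa)),\qquad W_2=H^1(L_{2,\p},E((\sigma\psi)\kappa)),$$
and the isomorphism $\sigma_*:W_1\rightarrow W_2$ induced by $\sigma$, do not depend on $\psi\in\Psi$. Choose a finite Galois extension $k/\Q_p$ which contains $L_{1,\p}$ and $L_{2,\p}$ and over which $\omega$, $\psi_0$ and $\sigma\psi_0$ become trivial. Restriction embeds both $W_i$ in $E\otimes\widehat{k^*}$.

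Extend the $E$-linear map $\log\circ\,\sigma_*:W_1\rightarrow\Cp$ to $E\otimes\widehat{k^*}$. The logarithm identifies $\Q_p\otimes\widehat{\mathcal O_k^*}$ with $k$, and $\Gal(k/\Q_p)$ is a $\Cp$-basis of $\Hom_{\Q_p}(k,\Cp)$. So on $E\otimes\widehat{\mathcal O_k^*}$ the extended map has the form $\sum_{\delta\in\Delta}a_\delta\log\circ\,\delta$. Here $a_\delta\in\Cp$, and $\Delta\subset G_{\Q_p}\subset G_\Q$ is a set of lifts of the elements of $\Gal(k/\Q_p)$.

The elements $x_\psi$ are combinations of units at $\p$. Localising Proposition \ref{scalar} at $\p$, we get
\begin{equation}\label{relation}
u\log y_\psi=\sum_{\delta\in\Delta}a_\delta\log(\delta x_\psi)\qquad\text{for all }\psi\in\Psi.
\end{equation}
The space $\Xi=E_0u+\sum_\delta E_0a_\delta$ has finite dimension over $\Q$ and does not depend on $\psi$. By (\ref{relation}), the elements
$$z_\psi=u\,y_\psi-\sum_{\delta\in\Delta}a_\delta\,\delta x_\psi\ \in\ \Xi\otimes\Qbar^*$$
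lie in the kernel of $\log$. By Corollary \ref{finite}, there is a single number field $N$ such that $G_N$ fixes all of them. We may take $N$ Galois over $\Q$ and containing $L_1L_2(\mu_{2p})$.

Consider the action of $G_N$ on $\Cp\otimes\Qbar^*$. It is trivial on $z_\psi$, it is by $(\delta\psi)^{-1}$ on $\delta x_\psi$, and it is by $(\sigma\psi)^{-1}$ on $uy_\psi$. The last vector is not zero, since its valuation at $\q_2$ is $u$. Eigenspaces for distinct characters are independent. Hence, on $G_N$, the character $\sigma\psi$ is either trivial or equal to one of the $\delta\psi$. This says that $\Psi$ is covered by the subgroups
$$Y_0=\{\psi\in X_{L_1}:\sigma\psi=1\text{ on }G_N\},\qquad
Y_\delta=\{\psi\in X_{L_1}:\sigma\psi=\delta\psi\text{ on }G_N\},$$
where $\delta$ runs through $\Delta$.

Finitely many translates of $\Psi$ cover $X_{L_1}$. By B.~H.~Neumann's lemma \cite{Neumann}, if a group is a finite union of cosets of subgroups, then one of these subgroups has finite index. Since $Y_0$ is finite and $X_{L_1}$ is infinite, some $Y_\delta$ has finite index.
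\end{proof}

\section{Isomorphisms of fields}\label{isomorphisms}

We first show that a subgroup of finite index in $X_L$ determines $L$.

\begin{lemma}\label{stabiliser}
Let $\Omega$ be $p$-saturated, let $Y\subset X_L$ have finite index, and let $N\supset L$ be a Galois number field. If $\tau\in G_\Q$ satisfies $\tau\psi=\psi$ on $G_N$ for all $\psi\in Y$, then $\tau\in G_L$.
\end{lemma}

\begin{proof}
Suppose that $\tau\notin G_L$, and choose $t$ with $p^t>[X_L:Y]$. Let $\QQ_1,\dots,\QQ_t$ be primes of $N$ above distinct rational primes that split completely in $N$. The $2t$ primes $\QQ_j$ and $\tau^{-1}\QQ_j$ have distinct restrictions to $L$. By Lemma \ref{saturated}(a), there is a character $\psi_j\in X_L$ which is non-trivial at $\QQ_j$ and trivial at the other $2t-1$ primes. The $\psi_j$ generate a group of order $p^t$, which contains a non-trivial $\psi\in Y$. For some $j$, the restriction of $\psi$ to $G_N$ is non-trivial at $\QQ_j$. But $\tau\psi$ is trivial there, because $\psi$ is trivial at $\tau^{-1}\QQ_j$.
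\end{proof}

\begin{theorem}\label{criterion}
Suppose that $\Omega_1$ and $\Omega_2$ are $p$-saturated and that $\Omega_1$ is totally real. Then $\sigma$ is induced by a field isomorphism if and only if $\sigma(D_{v_1})=D_{v_2}$ for some primes $v_i$ of $\Omega_i$ above $p$. The field isomorphism is then unique.
\end{theorem}

\begin{proof}
The condition is clearly necessary. Suppose that it holds. After replacing each $\Omega_i/K_i$ by a conjugate under $G_\Q$, we may assume that $v_i=\p|_{\Omega_i}$.

Fix $L_1$, and let $N$, $\delta$, $Y$ be as in Proposition \ref{characters}. Replacing $Y$ by the intersection of its conjugates, we may assume that it is stable under $\Gal(L_1/K_1)$. Let $g_i\in G_{K_i}$ satisfy $\sigma(g_1|_{\Omega_1})=g_2|_{\Omega_2}$. For $\psi\in Y$ we have
$$\delta g_1\psi=\sigma(g_1\psi)=g_2(\sigma\psi)=g_2\delta\psi\qquad\text{on }G_N.$$
By Lemma \ref{stabiliser},
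\begin{equation}\label{conjugation}
g_1^{-1}\delta^{-1}g_2\delta\in G_{L_1}.
\end{equation}
If $g_2\in G_{L_2}$ then $g_1\in G_{L_1}$, so $\delta^{-1}G_{L_2}\delta\subset G_{L_1}$. Conversely, $\delta G_{L_1}\delta^{-1}$ fixes the restrictions to $G_N$ of the characters in $\sigma Y$. So it is contained in $G_{L_2}$, by Lemma \ref{stabiliser} applied to $\Omega_2$. Thus $\delta(L_1)=L_2$. By (\ref{conjugation}), conjugation by $\delta$ is the isomorphism $\Gal(L_1/K_1)\rightarrow\Gal(L_2/K_2)$ given by $\sigma$. Taking fixed fields, we get $\delta(K_1)=K_2$.

The elements of $G_\Q$ with these properties form a non-empty closed set, which decreases as $L_1$ grows. By compactness some element belongs to all these sets. Its restriction to $\Omega_1$ induces $\sigma$.

For uniqueness, let $\tau\in G_\Q$ preserve $\Omega_1$ and $K_1$ and centralise $\Gal(\Omega_1/K_1)$. Then $\tau$ preserves every $L_1$ and fixes every character in $X_{L_1}$. By Lemma \ref{stabiliser} it is the identity on every $L_1$, hence on $\Omega_1$.
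\end{proof}

\begin{theorem}\label{main}
Let $p$ and $\ell$ be prime numbers, possibly equal. Suppose that $\Omega_1$ and $\Omega_2$ are $p$-saturated and $\ell$-saturated, that $\Omega_1$ is totally real, and that $\mu_\ell\subset\Omega_{1,v}$ for some prime $v$ above $p$. Then every isomorphism $\Gal(\Omega_1/K_1)\rightarrow\Gal(\Omega_2/K_2)$ is induced by a unique field isomorphism $\Omega_1\rightarrow\Omega_2$.
\end{theorem}

\begin{proof}
By Proposition \ref{correspondence} we have $\sigma(D_v)=D_w$ for some prime $w$ of $\Omega_2$. By Lemma \ref{cyclotomic}(a), $w$ lies above $p$. So Theorem \ref{criterion} applies.
\end{proof}

\begin{cor}\label{odd}
Let $\Sigma$ be a set of odd primes, $K_1$ a totally real number field and $K_2$ any number field. Assume one of the following.

(i) There are distinct $\ell,p\in\Sigma$ such that every prime factor of the order of $p$ modulo $\ell$ lies in $\Sigma$. This holds if $p\equiv1\bmod\ell$.

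(ii) There are $p\in\Sigma$ and a prime $v\mid p$ of $K_1$ with $\mu_p\subset K_{1,v}$.

Then every isomorphism $\Gal(K_1^\Sigma/K_1)\rightarrow\Gal(K_2^\Sigma/K_2)$ is induced by a unique field isomorphism. In particular, if such an isomorphism exists then $K_1\simeq K_2$, and the outer automorphism group of $\Gal(K_1^\Sigma/K_1)$ is $\mathrm{Aut}(K_1)$.
\end{cor}

\begin{proof}
The field $K_1^\Sigma$ is totally real. In case (i), Lemma \ref{saturated}(b) shows that its localisations above $p$ have no cyclic extension of degree in $\Sigma$. They therefore contain $\mu_\ell$, and Theorem \ref{main} applies. In case (ii) it applies with $\ell=p$. The last assertion follows because every automorphism of $K_1$ extends to $K_1^\Sigma$.
\end{proof}

\begin{cor}\label{two}
Suppose that $\Omega_1$ and $\Omega_2$ are totally real and have no totally real quadratic extension. Then every isomorphism $\Gal(\Omega_1/K_1)\rightarrow\Gal(\Omega_2/K_2)$ is induced by a unique field isomorphism. This applies to the maximal totally real $2$-extensions of any two totally real number fields.
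\end{cor}

\begin{proof}
Take $p=\ell=2$ in Theorem \ref{main}.
\end{proof}

\noindent{\it Remark.} For $p=3$, condition (ii) holds for $\Q(\sqrt d)$ with $d>0$ and $d\equiv6\bmod9$. For any odd $p$, let $F$ be an imaginary quadratic field in which $p$ splits. The maximal real subfield of $F(\mu_p)$ has degree $p-1$, and its completion at $p$ is $\Q_p(\mu_p)$. So every totally real number field has a totally real extension of degree at most $p-1$ which is determined by its maximal pro-$p$ Galois group.

\medskip

\noindent{\it Remark.} Suppose that $\Sigma=\{p\}$ and that no completion of $K_1$ above $p$ contains $\mu_p$. The decomposition groups above $p$ are then free pro-$p$ groups, and the argument of Proposition \ref{correspondence} does not detect them. We do not know how to verify the condition of Theorem \ref{criterion} in this case.

\end{document}
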